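\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title[$\Pi_2$-maximality and the large continuum]{Kaiser hulls, $\Pi_2$-maximality, and the large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Notation}{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ZFC}{\ensuremath{\mathsf{ZFC}}}
\newcommand{\CH}{\ensuremath{\mathsf{CH}}}
\newcommand{\CB}{\ensuremath{\mathsf{CB}}}
\newcommand{\OSC}{\ensuremath{\mathsf{OSC}}}
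\newcommand{\MM}{\ensuremath{\mathsf{MM}}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\Pre}{\mathrm{Pre}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rs}{{\restriction}}
\newcommand{\ap}[1]{\langle #1\rangle}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\lo}{lo}
\DeclareMathOperator{\hi}{hi}

\begin{document}

\begin{abstract}
Assuming large cardinals, the forcible $\Pi_2$-properties of $H_{\omega_2}$ can all be forced at once. They axiomatize the model companion of set theory, and they imply $2^{\aleph_0}=\aleph_2$. Asper\'o, Larson and Moore showed that there is no such maximal theory relative to $\CH$. We show that there is none relative to $2^{\aleph_0}>\aleph_2$ either.

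We give two $\Pi_2$-sentences for $(H_{\omega_2},\in,\omega_1)$ whose conjunction implies $2^{\aleph_0}=\aleph_2$. Given an inaccessible limit of measurable cardinals, each of them is forcible together with an arbitrarily large continuum. Hence, among the alternatives $\CH$, $2^{\aleph_0}=\aleph_2$ and $2^{\aleph_0}>\aleph_2$, only the second is consistent with all the $\Pi_2$-sentences that can be forced along with it.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Kaiser hulls and the size of the continuum}

The Kaiser hull of a first order theory $T$ consists of the $\Pi_2$-sentences true in all existentially closed models of $T$. If $T$ is complete, these are the $\Pi_2$-sentences consistent with the universal fragment of $T$. If $T$ has a model companion, they axiomatize it.

Viale \cite{VIALE} computed this object for set theory with large cardinals. His signature has predicates for the $\Delta_0$-formulae, for the non-stationary ideal and for definable universally Baire sets, and a constant for $\omega_1$. He shows that the universal fragment cannot be changed by forcing \cite[Thm.~3]{VIALE}. He also shows that a model companion exists, and that a $\Pi_2$-sentence belongs to it exactly when it can provably be forced to hold in $H_{\omega_2}$ \cite[Thm.~5]{VIALE}. The proof builds on Woodin's $\mathbb{P}_{\max}$ theory \cite{WOODIN} and on the theorem of Asper\'o and Schindler that $\MM^{++}$ implies $(*)$ \cite{ASPSCH}.

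The approach of \cite{VIALE} is to regard the forcible $\Pi_2$-sentences as a single theory and to read the value of the continuum off that theory. The value obtained there is $\aleph_2$, because one of the sentences in the Kaiser hull, due to Caicedo and Veli\v{c}kovi\'c \cite{CAIVEL}, codes every real by ordinals below $\omega_2$.

Someone who favours another value of the continuum has a natural reply: fix that value first, and maximize afterwards. This leads to a relative form of the Kaiser hull.

\begin{Notation}
A \emph{$\Pi_2$-sentence} is a sentence $\forall x\exists y\,\phi(x,y,\omega_1)$ with $\phi$ a $\Delta_0$-formula. It is always evaluated in $H_{\omega_2}$. \emph{Forcible} means true in some set forcing extension.
\end{Notation}

\begin{Definition}
For a sentence $\Phi$ of set theory, $\KH(\Phi)$ is the set of $\Pi_2$-sentences $\psi$ such that $\Phi\wedge\psi$ is forcible.
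\end{Definition}

The reply succeeds only if $\Phi$ is consistent with $\KH(\Phi)$. This is a weak form of the \emph{$\Pi_2$-compactness} of $\Phi$, a notion introduced by Shelah and Zapletal \cite{SHEZAP}. Whether $\CH$ has this property was asked by Woodin (see \cite{ALM}) and in \cite[Question 0.4]{SHEZAP}. Asper\'o, Larson and Moore \cite{ALM} answered negatively. They found two $\Pi_2$-sentences whose conjunction implies $2^{\aleph_0}=2^{\aleph_1}$, each of which is forcible with $\CH$ if there is an inaccessible limit of measurables.

This leaves the third alternative, which \cite{VIALE} does not consider and which to our knowledge has remained open:
\begin{quote}
\emph{Is there a maximal $\Pi_2$-theory of $H_{\omega_2}$ relative to $2^{\aleph_0}>\aleph_2$?}
\end{quote}

\subsection*{Main results}

The answer is no.

\begin{Theorem}\label{thm:main}
There are $\Pi_2$-sentences $\psi_1,\psi_2$ such that:
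\begin{enumerate}
\item\label{main:1} $\ZFC+\psi_1+\psi_2$ proves $2^{\aleph_0}=\aleph_2$.
\item\label{main:2} If there is an inaccessible limit of measurable cardinals, then each of $\psi_1,\psi_2$ is forcible together with $2^{\aleph_0}=\aleph_n$ for any given $3\leq n<\omega$. Each is also forcible together with $2^{\aleph_0}>\aleph_\alpha$ for any given $\alpha$.
\end{enumerate}
\end{Theorem}

The large cardinal hypothesis is the one used in \cite{ALM}, and no predicate for the non-stationary ideal is needed. The sentence $\psi_1$ is the conjunction of $\neg\CH$ with the well known club bounding principle $\CB$. The sentence $\psi_2$ is a coding principle $\OSC$, introduced in Section \ref{sec:sentences}. Most of the paper is devoted to its consistency.

\begin{Theorem}\label{thm:osc}
Let $\delta$ be an inaccessible limit of measurable cardinals, and let $\kappa>\delta$ be a cardinal with $\kappa^{<\delta}=\kappa$. There is a $\delta$-cc forcing which preserves $\omega_1$ and forces
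\[
\OSC\quad+\quad\delta=\omega_2\quad+\quad 2^{\aleph_0}=2^{\aleph_1}=\kappa .
\]
\end{Theorem}

Together with the results recalled above, this completes the picture.

\begin{Corollary}\label{cor:main}
Assume there are a supercompact cardinal and class many Woodin cardinals. Let $\Phi$ be either $2^{\aleph_0}=\aleph_n$ for some $1\le n<\omega$, or $2^{\aleph_0}>\aleph_2$. The following are equivalent:
\begin{enumerate}[(A)]
\item\label{cor:A} Some forcing extension satisfies $\Phi$ and all of $\KH(\Phi)$.
\item\label{cor:B} $\ZFC+\Phi+\KH(\Phi)$ is consistent.
\item\label{cor:C} $\Phi$ is $2^{\aleph_0}=\aleph_2$.
\end{enumerate}
\end{Corollary}

\subsection*{What was known about the large continuum}

Earlier work has made more and more $\Pi_2$-sentences simultaneously true with a large continuum. Asper\'o and Mota \cite{ASPMOT} obtained the forcing axiom for finitely proper posets of size $\aleph_1$. Gilton and Neeman \cite{GILNEE} obtained the open colouring axiom of Abraham, Rubin and Shelah with $2^{\aleph_0}=\aleph_3$. Asper\'o and Golshani \cite{ASPGOL} give a single model, with arbitrarily large continuum, of the forcing axiom for all proper posets of size $\aleph_1$ together with Measuring, Baumgartner's axiom and both open colouring axioms for sets of size $\aleph_1$. Theorem \ref{thm:main} shows that this accumulation cannot end in a model which has everything.

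The closest result in the opposite direction that we know of is Moore's theorem that the two open colouring axioms together imply $2^{\aleph_0}=\aleph_2$ \cite{MOOOCA}. It applies Todor\v{c}evi\'c's axiom to sets of reals of size greater than $\aleph_1$, so it is not a theorem about $\Pi_2$-sentences for $H_{\omega_2}$.

\subsection*{Splitting an axiom of the model companion}

The results of \cite{VIALE} constrain the possible examples. All forcing extensions have the same universal theory, so no example can be found below the $\Pi_2$ level. Any two forcible $\Pi_2$-sentences belong to the model companion, so they cannot contradict each other. Our two sentences can be viewed as splitting the axiom by which the model companion bounds the continuum into two halves, neither of which bounds it.

In the codings of Moore \cite{MOOMRP} and of Caicedo and Veli\v{c}kovi\'c \cite{CAIVEL}, an object is recovered from finitely many ordinals below $\omega_2$ by looking along a club. Since two clubs always meet, the choice of the club is irrelevant, and only $\aleph_2$ objects are coded. In $\OSC$ we let each countable ordinal carry infinitely many \emph{channels}, and the real has to appear on just one of them. Different reals can now use the same ordinals, on different channels and along different clubs. A real is still recovered along every subclub of its club. So the continuum is bounded by the least size of a base for the club filter, and $\CB$ provides a base of size $\aleph_2$.

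Several ingredients come from elsewhere. The plan of pairing a coding principle with a bounding principle is that of \cite{ALM}. The coding is a variant of the one in \cite{CAIVEL}, which uses oscillations in the sense of Todor\v{c}evi\'c \cite{TOD}. We collapse cardinals with Neeman's side conditions \cite{NEE}. The iteration, in which finitely many countable sets act on infinitely many coordinates, is in the spirit of \cite{ASPMOT}. In place of the symmetric systems used there we add in advance a covering family, which is a weak relative of Koszmider's semimorasses \cite{KOS}.

\subsection*{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:sentences} introduces $\CB$ and $\OSC$ and shows that together they bound the continuum.
\item Section \ref{sec:side} describes two preparatory forcings, and Section \ref{sec:iteration} defines the main iteration.
\item Section \ref{sec:stat} shows that finitely many coding requirements on distinct channels can be met together. This is where the measurable cardinals are used.
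\item Section \ref{sec:proper} proves that $\omega_1$ is preserved.
\item Section \ref{sec:proofs} proves the results stated above, and Section \ref{sec:questions} collects some comments.
\end{itemize}
The proofs of Theorems \ref{thm:main} and \ref{thm:osc} require only familiarity with proper forcing. We quote two results for them, Theorem \ref{thm:LS} and Fact \ref{fac:neeman}.

\section{The two sentences}\label{sec:sentences}

A \emph{filtration} of an ordinal $\mu\in[\omega_1,\omega_2)$ is a continuous, weakly $\subseteq$-increasing sequence $\ap{X_\xi:\xi<\omega_1}$ of countable sets with union $\mu$. Two filtrations of $\mu$ agree on a club. Clubs are always subsets of $\omega_1$.

\subsection{Club bounding}

\begin{definition}
$\CB$ is the following $\Pi_2$-sentence. For every $f:\omega_1\to\omega_1$ there are $\mu\in[\omega_1,\omega_2)$, a filtration $\ap{X_\xi:\xi<\omega_1}$ of $\mu$ and a club $D$ such that $f(\xi)<\otp(X_\xi)$ for all $\xi\in D$.
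\end{definition}

\begin{theorem}[Larson and Shelah \cite{LARSHE}]\label{thm:LS}
If there is an inaccessible limit of measurable cardinals, then $\CB+\CH$ is forcible.
\end{theorem}

\begin{fact}\label{fac:ccc}
$\CB$ is preserved by ccc forcing.
\end{fact}
\begin{proof}
Cardinals are preserved, and every new $f:\omega_1\to\omega_1$ is bounded everywhere by a function in the ground model.
\end{proof}

The next lemma adapts the argument by which Cummings and Shelah \cite{CUMSHE} compare domination modulo clubs with domination modulo bounded sets.

\begin{lemma}\label{lem:base}
$\CB$ implies that the club filter has a base of size at most $\aleph_2$.
\end{lemma}
\begin{proof}
For each $\mu\in[\omega_1,\omega_2)$ fix a filtration $\ap{X^\mu_\xi:\xi<\omega_1}$ and let $f_\mu(\xi)=\otp(X^\mu_\xi)$. The $\aleph_2$ sets $X^\mu_\xi$ are cofinal among the countable subsets of $\omega_2$. For each such set $a$, let $E_a$ be the club of limit ordinals closed under all $f_\mu$ with $\mu\in a\setminus\omega_1$. We show that every club $D$ contains a tail of some $E_a$.

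Let $D_0=D$. Using $\CB$, choose $\mu_n$ and clubs $D_{n+1}\subseteq D_n$ such that
\[
\min(D_n\setminus(\xi+1))<f_{\mu_n}(\xi)\qquad\text{for all }\xi\in D_{n+1}.
\]
Take $a$ containing every $\mu_n$, and let $\alpha\in E_a$ be above $\min\bigcap_nD_n$. The ordinals $\xi_n=\sup(D_n\cap\alpha)$ are non-increasing, so $\xi_n=\xi_{n+1}$ for some $n$. If $\xi_n<\alpha$, then $\xi_n\in D_{n+1}$. So $D_n$ has a point between $\xi_n$ and $f_{\mu_n}(\xi_n)<\alpha$, contrary to the definition of $\xi_n$. Hence $\xi_n=\alpha$, and $\alpha\in D_n\subseteq D$.
\end{proof}

\subsection{Coding by oscillations}

A \emph{ladder system} is a sequence $C=\ap{C_\beta:\beta<\omega_1\text{ limit}}$ in which each $C_\beta:\omega\to\beta$ is increasing and cofinal.

\begin{notation}
Let $C$ be a ladder system, and let $Y$ be a non-empty countable set of ordinals with no maximum. The \emph{$n$-th ladder point} of $Y$ is the $C_{\otp(Y)}(n)$-th element of $Y$. For $\zeta<\sup Y$, we let $\pos^C_Y(\zeta)\in\omega$ be the number of ladder points of $Y$ which are at most $\zeta$.

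Given an ordinal $\lambda$, write $X\lhd_\lambda Y$ if $X\subseteq Y$, both $Y\cap\lambda$ and $Y$ are as above, and
\[
\sup(X\cap\lambda)<\sup(Y\cap\lambda),\qquad \sup X<\sup Y.
\]
In this case $x=\pos^C_{Y\cap\lambda}[X\cap\lambda]$ and $y=\pos^C_Y[X]$ are finite subsets of $\omega$, and we set
\begin{align*}
\osc^C_\lambda(X,Y)&=\bigl|\{\,|y\cap n| : n\in x\,\}\bigr|,\\
h^C_\lambda(X,Y)&=\text{the least $n$ such that the $n$-th ladder point of $Y\cap\lambda$ is not in $X$}.
\end{align*}
If $X\lhd_\lambda Y$ fails, both values are $0$.
\end{notation}

\begin{fact}\label{fac:open}
If $X\lhd_\lambda Y$, there is a finite $a\subseteq X$ such that every $X'$ with $a\subseteq X'\subseteq X$ satisfies $X'\lhd_\lambda Y$ and gives the same values of $\osc^C_\lambda$ and $h^C_\lambda$ as $X$.
\end{fact}
\begin{proof}
Put in $a$ one witness for each element of $x$ and of $y$, and the first $h^C_\lambda(X,Y)$ ladder points of $Y\cap\lambda$.
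\end{proof}

Fix a recursive function $t:\omega\times\omega\to2^{<\omega}$ with the following property:
\begin{quote}
For every finite partial function $v$ from $\omega\times\omega$ to $2^{<\omega}$ there are infinitely many $m$ such that $t(d+m,k)=v(d,k)$ for all $(d,k)\in\dom(v)$.
\end{quote}
To build $t$, list each $v$ infinitely often and copy translates of the listed functions onto disjoint intervals of the first coordinate. We call the second argument of $t$ the \emph{channel}.

\begin{definition}\label{def:osc}
Let $C$ be a ladder system and $r\in2^\omega$. A \emph{$C$-code for $r$} consists of ordinals $\omega_1\le\lambda<\mu<\omega_2$, a filtration $\ap{X_\xi:\xi<\omega_1}$ of $\mu$ and a club $D$ with the following property. For every limit point $\alpha<\omega_1$ of $D$ there is $k<\omega$ such that, for every $n$,
\begin{equation}\label{eq:code}
r\rs n\subseteq t\bigl(\osc^C_\lambda(X_\xi,X_\alpha),k\bigr)\quad\text{for all sufficiently large }\xi\in D\cap\alpha.
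\end{equation}
$\OSC$ is the statement that for every ladder system $C$, every $r\in 2^\omega$ has a $C$-code.
\end{definition}

Being a $C$-code for $r$ is a $\Delta_1$-property in the parameter $\omega_1$, and codes belong to $H_{\omega_2}$. So $\OSC$ is equivalent to a $\Pi_2$-sentence.

\subsection{The conjunction}

\begin{proposition}\label{prop:conj}
$\CB+\OSC$ implies $2^{\aleph_0}\le\aleph_2$.
\end{proposition}
\begin{proof}
Fix a ladder system $C$ and a filtration $\ap{X^\mu_\xi:\xi<\omega_1}$ of each $\mu\in[\omega_1,\omega_2)$. By Lemma \ref{lem:base}, fix also a base of size at most $\aleph_2$ for the club filter, consisting of clubs.

Given $r\in2^\omega$, take a $C$-code $(\lambda,\mu,\ap{X_\xi:\xi<\omega_1},D)$ for it. Choose $E$ in the base such that $E\subseteq D$ and $X_\xi=X^\mu_\xi$ for all $\xi\in E$. Let $\alpha$ be the first limit point of $E$, and let $k$ witness (\ref{eq:code}) at $\alpha$. Then $r$ is the limit of the strings $t(\osc^C_\lambda(X^\mu_\xi,X^\mu_\alpha),k)$ as $\xi$ tends to $\alpha$ in $E$. Thus $r$ is determined by $(\lambda,\mu,E,k)$, and there are at most $\aleph_2$ such tuples.
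\end{proof}

\section{Two preparatory forcings}\label{sec:side}

From here to the end of Section \ref{sec:proofs} we fix $\delta$ and $\kappa$ as in Theorem \ref{thm:osc}. The symbols $\omega_1$, $V_\beta$ and $H_\theta$ refer to the ground model $V$ unless we say otherwise.

\begin{notation}
\emph{}
\begin{itemize}
\item $T$ is the set of $\beta<\delta$ such that $V_\beta\prec V_\delta$ and $\cf(\beta)>\omega$. It is stationary in $\delta$. Its elements are called \emph{stages}.
\item For $\beta\in T$, $\beta'$ is the next stage, and $\lambda_\beta<\mu_\beta$ are the first two measurable cardinals above $\beta$. Thus $2^\beta<\lambda_\beta<\mu_\beta<\beta'$.
\item $I=T\times\kappa$ is the set of \emph{coordinates}. The stage of the coordinate $(\beta,\iota)$ is $\beta$. We let $I_\beta=\{\beta\}\times\kappa$ and $I_{<\gamma}=(T\cap\gamma)\times\kappa$.
\item For a countable elementary submodel $N$ we write $\alpha_N=N\cap\omega_1$.
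\end{itemize}
\end{notation}

\subsection{A covering family}

\begin{definition}
A condition in $\bA$ is a triple $p=(J_p,o_p,\cA_p)$, where $J_p\subseteq I$ is countable, $o_p<\omega_1$, and $\cA_p$ is a countable set of pairs $(\alpha,s)$ with $\alpha<o_p$ and $s\subseteq J_p$. We let $p'\le p$ if:
\begin{enumerate}
\item $J_p\subseteq J_{p'}$, $o_p\le o_{p'}$ and $\cA_p\subseteq\cA_{p'}$;
\item whenever $(\alpha,s)\in\cA_{p'}$ and $\alpha<o_p$, there is $(\alpha,s_0)\in\cA_p$ with $s\cap J_p\subseteq s_0$.
\end{enumerate}
\end{definition}

This relation is transitive, and the coordinatewise union of a decreasing $\omega$-sequence is a lower bound for it. So $\bA$ is $\sigma$-closed. It has size $\kappa$.

\begin{lemma}\label{lem:Acc}
Let $\rho$ be regular with $\nu^{\aleph_0}<\rho$ for all $\nu<\rho$. Among any $\rho$ conditions of $\bA$ there are $\rho$ pairwise compatible ones.
\end{lemma}
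\begin{proof}
Thin out so that the sets $J_p$ form a $\Delta$-system with root $R$, and so that $o_p$ and $\{(\alpha,s\cap R):(\alpha,s)\in\cA_p\}$ do not depend on $p$. The union of two such conditions extends both.
\end{proof}

\subsection{The collapse}

A \emph{node} is either a countable $M\prec V_\delta$ or a set $V_\beta$ with $\beta\in T$. Let $\bS$ be Neeman's forcing for these nodes. Its conditions are the finite sets of nodes which are closed under intersections and can be listed as $Q_0\in Q_1\in\dots\in Q_n$. The order is reverse inclusion.

\begin{fact}[Neeman {\cite[Section 2]{NEE}}]\label{fac:neeman}
Let $\sigma\in\bS$ and let $Q$ be a node.
\begin{enumerate}
\item\label{S1} If $Q\in\sigma$, then $\sigma\cap Q\in\bS$. If moreover $\sigma^*\in\bS\cap Q$ extends $\sigma\cap Q$, then the closure of $\sigma\cup\sigma^*$ under intersections is a condition.
\item\label{S2} If $\sigma\in Q$, then the closure of $\sigma\cup\{Q\}$ under intersections is a condition.
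\end{enumerate}
\end{fact}

The next two lemmas are standard consequences. We include proofs for the reader's convenience.

\begin{lemma}\label{lem:addtrans}
For each $\beta\in T$, the conditions containing $V_\beta$ are dense in $\bS$.
\end{lemma}
\begin{proof}
By Fact \ref{fac:neeman}(\ref{S2}), a given condition has extensions with a node outside $V_\beta$. Choose such an extension $\sigma$ whose first node $Q\notin V_\beta$ has least possible rank. Suppose $Q\neq V_\beta$.

We first find $\gamma\in T\setminus\beta$ with $V_\gamma\in Q$. If $Q$ is transitive, take $\gamma=\beta$. If $Q$ is countable, then $Q\not\subseteq V_\beta$ because $\cf(\beta)>\omega$. Let $\gamma$ be the least ordinal of $Q$ which is at least $\beta$. If $\gamma=\beta$ we are done, so suppose $\gamma>\beta$. Then $Q\cap\gamma\subseteq\beta$, so $\cf(\gamma)>\omega$. Every function from $\delta$ to $\delta$ definable without parameters in $V_\delta$ maps $\beta$ into $\beta$. It therefore maps $Q\cap\gamma$ into $\gamma$, and by elementarity of $Q$ it maps $\gamma$ into $\gamma$. Applying this to the functions which bound the ranks of witnesses, we get $V_\gamma\prec V_\delta$. So $\gamma\in T$.

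All nodes of $\sigma\cap Q$ are in $V_\beta$, so $(\sigma\cap Q)\cup\{V_\gamma\}$ is a condition in $Q$. By Fact \ref{fac:neeman}(\ref{S1}) some extension of $\sigma$ contains $V_\gamma$. This contradicts the minimality of the rank of $Q$.
\end{proof}

\begin{lemma}\label{lem:Scc}
Among any $\delta$ conditions of $\bS$ there are $\delta$ pairwise compatible ones.
\end{lemma}
\begin{proof}
List them as $\ap{\sigma_\beta:\beta\in T}$ and extend them so that $V_\beta\in\sigma_\beta$. By pressing down and thinning out, we get an unbounded set of indices on which $\sigma_\beta\cap V_\beta$ is constant and $\sigma_\beta\in V_\gamma$ whenever $\beta<\gamma$. Now apply Fact \ref{fac:neeman}(\ref{S1}) with $Q=V_\gamma$.
\end{proof}

\begin{notation}
Let $g\times G$ be $V$-generic for $\bA\times\bS$. Put
\[
\cA=\bigcup_{p\in g}\cA_p,\qquad\cG=\bigcup G.
\]
For $\gamma\in T\cup\{\delta\}$ let $\bS_\gamma=\bS\cap V_\gamma$ and $G_\gamma=G\cap V_\gamma$. For $\beta\in T$ let
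\[
\bS/G_\beta=\{\sigma\in\bS:V_\beta\in\sigma\text{ and }\sigma\cap V_\beta\in G_\beta\}.
\]
\end{notation}

The set $\cG$ is closed under intersections, and $G$ consists of the conditions contained in $\cG$. By Fact \ref{fac:neeman}(\ref{S1}) and Lemma \ref{lem:addtrans}, the map $\sigma\mapsto\sigma\cap V_\beta$ is a projection from a dense subset of $\bS$ to $\bS_\beta$. So $G_\beta$ is $V[g]$-generic for $\bS_\beta$, and $V[g][G]$ is an extension of $V[g][G_\beta]$ by $\bS/G_\beta$. We also write $G$ for the generic filter of this quotient.

\begin{lemma}\label{lem:quot}
Let $\beta\in T$ and let $Q$ be a countable node with $V_\beta\in Q$.
\begin{enumerate}
\item\label{Q1} If $\sigma\in Q\cap(\bS/G_\beta)$ and $Q\cap V_\beta\in\bigcup G_\beta$, then the closure of $\sigma\cup\{Q\}$ under intersections is in $\bS/G_\beta$.
\item\label{Q2} If $Q\in\sigma\in\bS/G_\beta$, then $\sigma\cap Q\in\bS/G_\beta$. Every extension of $\sigma\cap Q$ in $Q\cap(\bS/G_\beta)$ is compatible with $\sigma$ in $\bS/G_\beta$.
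\item\label{Q3} Let $W$ be a generic extension of $V[g][G_\beta]$. Let $M$ be a countable elementary submodel of a large $H_\theta^W$ with $\bS/G_\beta\in M$ and $M\cap V_\delta=Q$. Then every $\sigma\in\bS/G_\beta$ containing $Q$ is $(M,\bS/G_\beta)$-generic.
\end{enumerate}
\end{lemma}
\begin{proof}
For (\ref{Q1}) and (\ref{Q2}), the relevant closures are conditions by Fact \ref{fac:neeman}. Each of the nodes we start from has a trace on $V_\beta$ which is either $V_\beta$ or an element of $\bigcup G_\beta$. A node of the closure which belongs to $V_\beta$ is a finite intersection of these traces, so it is in $\bigcup G_\beta$. Hence the closure is in $\bS/G_\beta$.

For (\ref{Q3}), let $\cD\in M$ be dense and let $\sigma'\le\sigma$. Extend $\sigma'\cap Q$ to an element of $\cD\cap M$. This element lies in $Q$, so it is compatible with $\sigma'$ by (\ref{Q2}).
\end{proof}

We finally extract a filtration of $\mu_\beta$. Let $\cC_\beta$ be the set of countable $M\in\cG$ with $V_\beta\in M\in V_{\beta'}$. In any condition, the nodes lying between two members of $\cC_\beta$ are countable. So $\cC_\beta$ is linearly ordered by $\in$, and its members $M$ have distinct values $\alpha_M$. Given $\zeta<\mu_\beta$ and a condition $\sigma$ containing $V_\beta$ and $V_{\beta'}$, we can add to $\sigma$ a countable node containing $\sigma$ and $\zeta$, by Fact \ref{fac:neeman}(\ref{S2}). Its trace on $V_{\beta'}$ is then forced into $\cC_\beta$. So the sets
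\[
X^\beta_\xi=\bigcup\{M\cap\mu_\beta: M\in\cC_\beta,\ \alpha_M<\xi\}\qquad(\xi<\omega_1)
\]
form a filtration $\vec X^\beta$ of $\mu_\beta$, which belongs to $V[G_{\beta'}]$.

\section{The iteration}\label{sec:iteration}

Each coordinate $j$ of stage $\beta$ will add a club $D_j$. Together with $\lambda_\beta$, $\mu_\beta$ and $\vec X^\beta$, this club will be a code for a real which was added before stage $\beta$.

\subsection{The conditions}

\begin{definition}\label{def:Sigma}
Let $\beta\in T$, let $C$ be a ladder system, and let $r\in2^\omega$, $k<\omega$ and $\alpha<\omega_1$. If $X^\beta_\xi\lhd_{\lambda_\beta}X^\beta_\alpha$ for all $\xi<\alpha$, let
\[
\Sigma^\beta(C,r,k,\alpha)=\Bigl\{\xi<\alpha:\ t\bigl(\osc^C_{\lambda_\beta}(X^\beta_\xi,X^\beta_\alpha),k\bigr)=r\rs h^C_{\lambda_\beta}(X^\beta_\xi,X^\beta_\alpha)\Bigr\}.
\]
Otherwise let $\Sigma^\beta(C,r,k,\alpha)=\emptyset$.
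\end{definition}

Fact \ref{fac:open} and the continuity of $\vec X^\beta$ show that these sets are clopen:

\begin{fact}\label{fac:clopen}
If $0<\xi<\alpha$, there is $\eta<\xi$ such that $(\eta,\xi]$ is contained in or disjoint from $\Sigma^\beta(C,r,k,\alpha)$.
\end{fact}

\begin{definition}
\emph{}
\begin{itemize}
\item A \emph{block} is a pair $(\alpha,s)$ with $\alpha<\omega_1$ and $s$ a non-empty countable subset of $I$. Its \emph{height} is $\alpha$, and its coordinates are the elements of $s$.
\item A \emph{promise} is a tuple $(j,\alpha,\nu,k)$ with $j\in I$, $\nu<\alpha<\omega_1$ and $k<\omega$. It has coordinate $j$, height $\alpha$ and channel $k$.
\item A \emph{precondition} is a triple $q=(c_q,\cB_q,\cP_q)$, where $c_q\in\Add(\omega,\kappa)$, $\cB_q$ is a finite set of blocks and $\cP_q$ is a finite set of promises. $\Pre$ is the set of preconditions.
\item $\pt_q(j)$ is the set of heights of the blocks and promises of $q$ which have $j$ as a coordinate. Its elements are the \emph{points of $q$ at $j$}.
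\item $q'\le q$ if $c_{q'}\supseteq c_q$, $\cP_{q'}\supseteq\cP_q$, and for each $(\alpha,s)\in\cB_q$ there is $(\alpha,s')\in\cB_{q'}$ with $s\subseteq s'$.
\item $q\rs\beta$ is obtained from $q$ by keeping $c_q$, keeping the promises with coordinate in $I_{<\beta}$, and replacing each block $(\alpha,s)$ by $(\alpha,s\cap I_{<\beta})$. The block is dropped if this intersection is empty.
\end{itemize}
Unions of preconditions are taken componentwise.
\end{definition}

Since $\bA$ is $\sigma$-closed, $\Pre$ is the same in $V$ and in $V[g]$. We always use this ground model set, which has size $\kappa$. Using $\kappa^{<\delta}=\kappa$, fix in $V$ a list $\vec z=\ap{z_\iota:\iota<\kappa}$ of all subsets of $\omega_1\times\bA\times\bS\times\Pre$ of size less than $\delta$. Fix also an absolute way of coding by subsets of $\omega_1$ the pairs $(C,r)$ consisting of a ladder system and an element of $2^\omega$, and fix one such pair in $V$ as a default.

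Working in $V[g][G]$, we define $\bP_\gamma\subseteq\Pre$ by recursion on $\gamma\in T\cup\{\delta\}$. Once $\bP_\beta$ is defined, we attach to each $j=(\beta,\iota)\in I_\beta$ the following $\bP_\beta$-names:
\begin{itemize}
\item $\dot A_j=\{(\check\xi,q): q\in\bP_\beta\text{ and }(\xi,p,\sigma,q)\in z_\iota\text{ for some }p\in g,\ \sigma\in G_\beta\}$;
\item $(\dot C_j,\dot r_j)$, for the pair coded by $\dot A_j$, or for the default pair if $\dot A_j$ codes none;
\item $\dot\Sigma_j(k,\alpha)$, for the set $\Sigma^\beta(\dot C_j,\dot r_j,k,\alpha)$.
\end{itemize}

\begin{definition}\label{def:P}
A precondition $q$ is in $\bP_\gamma$ if all its coordinates are in $I_{<\gamma}$ and
\begin{enumerate}[(P1)]
\item[(P0)] for each $(\alpha,s)\in\cB_q$ there is $(\alpha,s')\in\cA$ with $s\subseteq s'$,
\end{enumerate}
and, for every $\beta\in T\cap\gamma$, we have $q\rs\beta\in\bP_\beta$ and:
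\begin{enumerate}[(P1)]
\item if $(\alpha,s)\in\cB_q$, then distinct promises of $q$ with height $\alpha$ and coordinates in $s\cap I_\beta$ have distinct channels;
\item if $(j,\alpha,\nu,k)\in\cP_q$, $j\in I_\beta$ and $\zeta\in\pt_q(j)\cap(\nu,\alpha)$, then for some $\eta<\zeta$
\[
q\rs\beta\Vdash_{\bP_\beta}(\eta,\zeta]\subseteq\dot\Sigma_j(k,\alpha).
\]
\end{enumerate}
\end{definition}

The first poset $\bP_{\min T}$ is a copy of $\Add(\omega,\kappa)$. The forcing relation in (P2) is absolute for models containing $\bP_\beta$, $\dot A_j$ and $\vec X^\beta$. So the recursion up to $\gamma$ can be carried out in $V[g][G_\gamma]$, and $\bP_\gamma\in V[g][G_\gamma]$. In $V$ let
\[
\bQ_\gamma=\{(p,\sigma,q)\in\bA\times\bS_\gamma\times\Pre:(p,\sigma)\Vdash\check q\in\dot\bP_\gamma\}.
\]
This is a dense subset of $(\bA\times\bS_\gamma)*\dot\bP_\gamma$. The forcing for Theorem \ref{thm:osc} is $\bQ_\delta$.

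\subsection{Amalgamation and chain conditions}

\begin{lemma}\label{lem:union}
Let $\beta\in T\cap\gamma$ and $q,q'\in\bP_\gamma$. Let $w\in\bP_\beta$ extend $q\rs\beta$ and $q'\rs\beta$, and put $u=w\cup q\cup q'$. Assume that for every stage $\epsilon\in[\beta,\gamma)$:
\begin{enumerate}
\item $u$ satisfies \textup{(P1)} at $\epsilon$;
\item if $(j,\alpha,\nu,k)\in\cP_u$, $j\in I_\epsilon$ and $\zeta\in\pt_u(j)\cap(\nu,\alpha)$, then for some $\eta<\zeta$ the inclusion $(\eta,\zeta]\subseteq\dot\Sigma_j(k,\alpha)$ is forced by $q\rs\epsilon$, or by $q'\rs\epsilon$, or (when $\epsilon=\beta$) by $w$.
\end{enumerate}
Then $u\in\bP_\gamma$, and $u$ extends $w$, $q$ and $q'$.
\end{lemma}
\begin{proof}
(P0) is clear. We check (P1) and (P2) by induction on the stage $\epsilon$, so that we may assume $u\rs\epsilon\in\bP_\epsilon$.

At a stage $\epsilon<\beta$, the promises and points of $u$ are those of $w$. Moreover the trace on $I_\epsilon$ of each block of $u$ is contained in a block of $w$ of the same height. Since $u\rs\epsilon\le w\rs\epsilon$, both clauses are inherited from $w$. At a stage $\epsilon\ge\beta$ they follow from the assumptions, since $u\rs\epsilon$ extends $w$, $q\rs\epsilon$ and $q'\rs\epsilon$.
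\end{proof}

Taking $q'=q$, we see that $w\cup q$ is a condition whenever $w\in\bP_\beta$ extends $q\rs\beta$. So $\bP_\beta$ is a complete suborder of $\bP_\gamma$.

\begin{lemma}\label{lem:cc}
$\bQ_\delta$ is $\delta$-cc, and $\bQ_\beta$ is $(2^\beta)^+$-cc for $\beta\in T$.
\end{lemma}
\begin{proof}
Let $\rho$ be $\delta$ or $(2^\beta)^+$ respectively, and consider $\rho$ conditions $(p,\sigma,q)$. By Lemmas \ref{lem:Acc} and \ref{lem:Scc}, and since $|\bS_\beta|=\beta$, we may assume that the pairs $(p,\sigma)$ are pairwise compatible. We may also assume that the $c_q$ are pairwise compatible, and that the countable sets of coordinates of the $q$'s form a $\Delta$-system with root $R$. Finally we may assume that all the $q$'s have the same promises and the same points at each $j\in R$.

Take two of these conditions, with third components $q$ and $q'$, and work below a common extension of their first two components. A promise of $q'$ whose coordinate lies in a block of $q$ has its coordinate in $R$, so it is a promise of $q$. The same holds with $q,q'$ exchanged. So $q\cup q'$ satisfies (P1). At each coordinate, all the promises and points of $q\cup q'$ come from a single one of $q,q'$. Hence $q\cup q'$ is a condition, by Lemma \ref{lem:union} applied at the first stage with $w=(c_q\cup c_{q'},\emptyset,\emptyset)$. (For $\bQ_{\min T}$ there are only Cohen parts, and nothing needs to be checked.)
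\end{proof}

\subsection{Good models}

In $V$ let $\theta=(2^\kappa)^+$, $\theta^*=(2^\theta)^+$ and $\chi=(2^{\theta^*})^+$. A \emph{model} is a countable $N\prec H_\chi$ in $V$ which contains $\delta$, $\kappa$, $\vec z$ and the default pair. A model contains all the objects of $V$ defined from these, for instance $H_\theta$, $H_{\theta^*}$ and $\ap{\bQ_\gamma:\gamma\in T\cup\{\delta\}}$.

\begin{definition}\label{def:good}
A model $N$ is \emph{good} if:
\begin{enumerate}
\item\label{G1} $N\cap V_\delta\in\cG$ and $N[g][G]\cap V=N$;
\item\label{G2} $(\alpha_N,N\cap I)\in\cA$;
\item\label{G3} whenever $(\alpha,s)\in\cA$ and $\alpha<\alpha_N$, the set $s\cap N$ is contained in a countable set which belongs to $N$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
If $N$ is a model and $(p,\sigma)\in N\cap(\bA\times\bS)$, then some extension of $(p,\sigma)$ forces that $N$ is good.
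\end{lemma}
\begin{proof}
Let $\ap{p_n:n<\omega}$ be a decreasing sequence in $N\cap\bA$ below $p$ which meets all the dense sets in $N$. Put
\[
p^*=\Bigl(N\cap I,\ \alpha_N+1,\ \{(\alpha_N,N\cap I)\}\cup\bigcup_n\cA_{p_n}\Bigr).
\]
Then $p^*$ extends every $p_n$. So it forces $N[g]\cap V=N$, and it forces (\ref{G2}). Suppose $p'\le p^*$, $(\alpha,s)\in\cA_{p'}$ and $\alpha<\alpha_N$. Then $s\cap N\subseteq s_0$ for some $(\alpha,s_0)\in\bigcup_n\cA_{p_n}\subseteq N$. So $p^*$ forces (\ref{G3}).

By Fact \ref{fac:neeman}(\ref{S2}), extend $\sigma$ to a condition containing $N\cap V_\delta$. This condition is $(N[g],\bS)$-generic, by Fact \ref{fac:neeman}(\ref{S1}) and the argument for Lemma \ref{lem:quot}(\ref{Q3}). This gives (\ref{G1}).
\end{proof}

\section{Meeting finitely many promises}\label{sec:stat}

\subsection{Realizing prescribed oscillations}

We recall the usual end-extension property of a normal measure $U$ on $\nu$. Let $U\in Z\prec H_{\theta^*}$ with $|Z|<\nu$, and let $\zeta\in\bigcap(U\cap Z)$. Put
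\[
Z[\zeta]=\{f(\zeta):f\in Z\text{ is a function with domain }\nu\}.
\]
Then $Z\prec Z[\zeta]\prec H_{\theta^*}$, $\zeta\in Z[\zeta]$ and $|Z[\zeta]|=|Z|$. By normality, $Z[\zeta]\cap\zeta=Z\cap\nu$.

The ladder systems and reals in the next lemma may belong to any outer model of $V$.

\begin{lemma}\label{lem:osc}
Let $N$ be a model, $\beta\in N\cap T$ and $e\in N\cap H_{\theta^*}$. Write $\lambda=\lambda_\beta$, $\mu=\mu_\beta$ and $\rho=2^\beta$. For $i<n$ let $C^i$ be a ladder system, $r_i\in2^\omega$ and $k_i<\omega$, with the $k_i$ pairwise distinct.

Then there is $B\in N$ with $\rho\cup\{e\}\subseteq B\prec H_{\theta^*}$ such that $X=B\cap N\cap\mu$ satisfies $X\lhd_\lambda N\cap\mu$ and
\[
t\bigl(\osc^{C^i}_\lambda(X,N\cap\mu),k_i\bigr)=r_i\rs h^{C^i}_\lambda(X,N\cap\mu)\qquad\text{for all }i<n.
\]
\end{lemma}
\begin{proof}
Fix normal measures $U_\lambda,U_\mu\in N$ on $\lambda$ and $\mu$. Choose in $N$ elementary submodels $Z_0\subseteq Y_0$ of $H_{\theta^*}$, of sizes $\rho$ and $\lambda$, with $\rho\cup\{e,U_\lambda,U_\mu\}\subseteq Z_0$ and $\lambda\subseteq Y_0$. Write
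\[
\lo_i=\pos^{C^i}_{N\cap\lambda},\qquad\hi_i=\pos^{C^i}_{N\cap\mu}.
\]
These maps are monotone, and they are unbounded on $N\cap\lambda$ and on $N\cap\mu$ respectively.

For $m\ge1$ we choose recursively first $\zeta_m\in N\cap\bigcap(U_\mu\cap Y_{m-1})$ and then $\xi_m\in N\cap\bigcap(U_\lambda\cap Z_{m-1})$. We set $Y_m=Y_{m-1}[\zeta_m]$ and $Z_m=Z_{m-1}[\xi_m]$, and we require for all $i<n$ that
\begin{equation}\label{eq:sep}
\begin{gathered}
\max\bigl\{\lo_i(\sup(Z_{m-1}\cap\lambda)),\ \hi_i(\sup(Y_{m-1}\cap\mu))\bigr\}<\hi_i(\zeta_m),\\
\hi_i(\sup(Y_m\cap\mu))<\lo_i(\xi_m).
\end{gathered}
\end{equation}
This is possible. Each $Y_m$ and $Z_m$ is in $N$, so the suprema above are in $N\cap\lambda$ or in $N\cap\mu$. The measure one sets from which we choose are in $N$, so they are cofinal in $N\cap\lambda$ or in $N\cap\mu$.

Since $Z_0\cup\lambda\subseteq Y_0$, every $Z_m$ is contained in $Y_0$. So for $l\le m$ we may define
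\[
B_{m,0}=Z_m,\qquad B_{m,l}=B_{m,l-1}[\zeta_l]\subseteq Y_l\quad(l\geq 1).
\]
Let $B_m=B_{m,m}\in N$ and $X_m=B_m\cap N\cap\mu$. As $|B_m|=\rho$, we have $X_m\lhd_\lambda N\cap\mu$. By the end-extension property, for $1\le l\le m$:
\begin{itemize}
\item $B_m\cap\lambda=Z_m\cap\lambda$;
\item the set $(Z_l\setminus Z_{l-1})\cap\lambda$ has least element $\xi_l$;
\item the set $(B_{m,l}\setminus B_{m,l-1})\cap\mu$ has least element $\zeta_l$ and is contained in $Y_l$.
\end{itemize}

\begin{claim}
For each $i<n$ there are $d_i,h_i<\omega$ such that, for all large $m$,
\[
\osc^{C^i}_\lambda(X_m,N\cap\mu)=d_i+m\quad\text{and}\quad h^{C^i}_\lambda(X_m,N\cap\mu)=h_i.
\]
\end{claim}
\begin{proof}
For $1\le l\le m$ put
\begin{align*}
x_0&=\lo_i[Z_0\cap N\cap\lambda],& x_l&=\lo_i[(Z_l\setminus Z_{l-1})\cap N\cap\lambda],\\
y_{m,0}&=\hi_i[Z_m\cap N\cap\mu],& y_{m,l}&=\hi_i[(B_{m,l}\setminus B_{m,l-1})\cap N\cap\mu].
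\end{align*}
The sets with $l\ge1$ are non-empty. By (\ref{eq:sep}) they are arranged as
\[
x_0\cup y_{m,0}<y_{m,1}<x_1<y_{m,2}<x_2<\dots<y_{m,m}<x_m,
\]
where $<$ means that every element of the left set is below every element of the right one. So each $x_l$ with $l\ge1$ contributes exactly one new value to the oscillation:
\[
\osc^{C^i}_\lambda(X_m,N\cap\mu)=\bigl|\{|y_{m,0}\cap\ell|:\ell\in x_0\}\bigr|+m.
\]
The sets $y_{m,0}$ increase with $m$ and are all bounded by $\hi_i(\zeta_1)$. Hence they are eventually constant, which gives $d_i$.

By (\ref{eq:sep}) again, $\lo_i(\xi_1)\ge\lo_i(\sup(Z_0\cap\lambda))+2$. So some ladder point of $N\cap\lambda$ lies strictly between $\sup(Z_0\cap\lambda)$ and $\xi_1$. Since $B_m\cap\xi_1=Z_0\cap\lambda$ for all $m$, the first ladder point missing from $X_m$ does not depend on $m$. This gives $h_i$.
\end{proof}

As the $k_i$ are distinct, $(d_i,k_i)\mapsto r_i\rs h_i$ is a function. By the choice of $t$, there are arbitrarily large $m$ with $t(d_i+m,k_i)=r_i\rs h_i$ for all $i<n$. Take $B=B_m$ for a large enough such $m$.
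\end{proof}

\subsection{The sets $\Sigma^\beta$ meet the clubs of a good model}

The next lemma uses that $\vec X^\beta$ is added by finite conditions, generically over the ladder systems handled at stage $\beta$.

\begin{lemma}\label{lem:stat}
Let $N$ be good and $\beta\in N\cap T$. Let $K$ be $V[g][G]$-generic for $\bP_\beta$, and assume $N[g][G][K]\cap V=N$. For $i<n$ let $C^i$ be a ladder system and $r_i\in2^\omega$, both in $V[g][G_\beta][K]$, and let the $k_i<\omega$ be pairwise distinct. Then every club $E\in N[g][G][K]$ meets
\[
\alpha_N\cap\bigcap_{i<n}\Sigma^\beta(C^i,r_i,k_i,\alpha_N).
\]
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_\beta$, $\mu=\mu_\beta$ and $W=V[g][G_\beta][K]$. Then $W$ is an extension of $V$ by $\bQ_\beta$. Since $\bP_\beta\in V[g][G_\beta]$, the product lemma shows that $G$ is $W$-generic for $\bS/G_\beta$.

For an elementary submodel $M\in V$ containing $\bQ_\beta$, write $M^W$ for $M[g][G_\beta][K]$. Thus $N^W\prec H_\chi^W$, $N^W\cap V=N$ and $N[g][G][K]=N^W[G]$. Choose an $\bS/G_\beta$-name $\dot E\in N^W$ for $E$ which is forced to be a club subset of $\omega_1$. We may take $\dot E$ to be the value of a $\bQ_\beta$-name $\ddot E\in N\cap H_\theta$.

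In $W$, let $\cM$ be the set of countable $M\prec H_\theta$ such that
\[
M\in V,\qquad\beta,\delta,\bQ_\beta\in M,\qquad M\cap V_\beta\in\bigcup G_\beta,\qquad M^W\cap V=M.
\]
Then $\cM\in N^W$. Moreover $N\cap H_\theta\in\cM$, because $N\cap V_\beta$ is the intersection of two members of $\cG$. It follows that
\begin{equation}\label{eq:cof}
\text{every element of $H_\theta$ belongs to some }M\in\cM.
\end{equation}
Indeed, if there were a counterexample there would be one in $N^W\cap V=N$, and it would belong to $N\cap H_\theta$.

We now argue by density in $W$. Let $\sigma\in\bS/G_\beta$ contain $N\cap V_\delta$. Since $G$ contains such a condition, it suffices to extend $\sigma$ to a condition forcing the conclusion for $\dot E$.

Apply Lemma \ref{lem:osc} with $e=(\sigma\cap N,\ddot E,\beta,\delta,\bQ_\beta,H_\theta)$ to get $B\in N$. By Fact \ref{fac:open}, choose a finite $a\subseteq B\cap N\cap\mu$ which works for the pair $(B\cap N\cap\mu,N\cap\mu)$ and for all the $C^i$. Let $x=(a,\sigma\cap N,\ddot E)$, so that $x\in B\cap N\cap H_\theta$.

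Since $\bQ_\beta$ is $(2^\beta)^+$-cc and $2^\beta\subseteq B$, we have $B^W\cap V=B$. Also $\cM\in B^W\prec H_{\theta^*}^W$. So by (\ref{eq:cof}) some $M\in\cM\cap B$ contains $x$, and being countable this $M$ is a subset of $B$. Thus $W$ satisfies
\[
\exists M\in\cM\ (x\in M\subseteq B).
\]
The parameters are in $N^W$, so we may fix such an $M$ in $N^W\cap V=N$. Then $a\subseteq M\cap\mu\subseteq B\cap N\cap\mu$. By the choice of $a$ and $B$,
\begin{equation}\label{eq:M}
t\bigl(\osc^{C^i}_\lambda(M\cap\mu,N\cap\mu),k_i\bigr)=r_i\rs h^{C^i}_\lambda(M\cap\mu,N\cap\mu)\qquad\text{for all }i<n.
\end{equation}

Let $Q=M\cap V_\delta$. By Lemma \ref{lem:quot}(\ref{Q1}), the closure of $(\sigma\cap N)\cup\{Q\}$ under intersections is in $\bS/G_\beta$. It belongs to $N\cap V_\delta$, so by Lemma \ref{lem:quot}(\ref{Q2}) it has a common extension $\sigma'$ with $\sigma$ in $\bS/G_\beta$. By Lemma \ref{lem:quot}(\ref{Q3}), $\sigma'$ is generic for both $M^W$ and $N^W$. The extensions of these two models contain $\vec X^\beta$ and the value of $\dot E$. So $\sigma'$ forces
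\[
\alpha_M\in\dot E,\qquad X^\beta_{\alpha_M}=M\cap\mu,\qquad X^\beta_{\alpha_N}=N\cap\mu.
\]
It also forces that, for $\xi<\alpha_N$, the suprema of $X^\beta_\xi\cap\lambda$ and of $X^\beta_\xi$ are in $N\cap\lambda$ and $N\cap\mu$ respectively. Hence it forces $X^\beta_\xi\lhd_\lambda X^\beta_{\alpha_N}$ for these $\xi$. Since $\alpha_M<\alpha_N$, equation (\ref{eq:M}) shows that $\sigma'$ forces $\alpha_M$ into every $\Sigma^\beta(C^i,r_i,k_i,\alpha_N)$.
\end{proof}

\section{Preservation of $\omega_1$}\label{sec:proper}

For a good model $N$ and $\gamma\in T\cup\{\delta\}$, let $m^N_\gamma$ be the precondition consisting of the single block $(\alpha_N,N\cap I_{<\gamma})$. If $\gamma=\min T$, let it be the empty precondition. By Definition \ref{def:good}(\ref{G2}), $m^N_\gamma\in\bP_\gamma$. Clearly $m^N_\gamma\rs\beta=m^N_\beta$ for $\beta<\gamma$.

\begin{theorem}\label{thm:proper}
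Let $N$ be good and let $\gamma\in N\cap(T\cup\{\delta\})$. Then $m^N_\gamma$ is $(N[g][G],\bP_\gamma)$-generic. In particular, $N[g][G][K]\cap V=N$ whenever $K$ is $V[g][G]$-generic for $\bP_\gamma$ and contains $m^N_\gamma$.
\end{theorem}
\begin{proof}
We argue by induction on $\gamma$. The first poset is ccc, so assume $\gamma>\min T$. Let $\cD\in N[g][G]$ be open and dense in $\bP_\gamma$, and let $q\in\cD$ extend $m^N_\gamma$. We must find $q'\in\cD\cap N$ compatible with $q$.

Let $\beta$ be the largest stage of a coordinate $j\in N$ at which $q$ has a promise, or $\min T$ if there is no such coordinate. Then $\beta\in N\cap\gamma$. Let $F$ be the finite set of $j\in N\cap I_\beta$ at which $q$ has a promise. Thus
\begin{equation}\label{eq:F}
\text{if $q$ has a promise at $j\in N$ and $j$ has stage at least $\beta$, then }j\in F.
\end{equation}
Let $K$ be $V[g][G]$-generic for $\bP_\beta$ with $q\rs\beta\in K$, and put $N_1=N[g][G][K]$. By the inductive hypothesis, $N_1\cap V=N$. Compatibility in $\bP_\gamma$ is absolute, so we may look for $q'$ while working in $V[g][G][K]$.

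Call a block, promise or point of $q$ \emph{low} if its height is below $\alpha_N$. By (P0) and Definition \ref{def:good}(\ref{G3}), there is a countable $s^*\in N$ which contains $s\cap N$ for every low block $(\alpha,s)$ of $q$. Note that $s^*\subseteq N$.

For $j\in F$ we have $\alpha_N\in\pt_q(j)$, since $q\le m^N_\gamma$. So by (P2) we can choose $\eta_0<\alpha_N$, above all the low heights of $q$, such that
\begin{equation}\label{eq:high}
q\rs\beta\Vdash(\eta_0,\alpha_N]\subseteq\dot\Sigma_j(k,\alpha)\quad\text{whenever }(j,\alpha,\nu,k)\in\cP_q,\ j\in F,\ \nu<\alpha_N<\alpha.
\end{equation}

For $\eta\in[\eta_0,\omega_1)$, say that $q'$ is an \emph{$\eta$-copy} if $q'\in\cD$, $q'\rs\beta\in K$, and:
\begin{enumerate}[(a)]
\item\label{copy:a} for each $j\in F$, the points and promises of $q'$ at $j$ of height at most $\eta$ are exactly the low points and promises of $q$ at $j$;
\item\label{copy:b} if $q'$ has a promise at $j\in s^*$ and $j$ has stage at least $\beta$, then $j\in F$.
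\end{enumerate}
All the parameters of this definition are in $N_1$. By (\ref{eq:F}), $q$ itself is an $\eta$-copy for every $\eta\in[\eta_0,\alpha_N)$. By elementarity there is an $\eta$-copy $q_\eta$ for every $\eta\in[\eta_0,\omega_1)$, and we may take the map $\eta\mapsto q_\eta$ in $N_1$. Let $E\in N_1$ be the club of limit $\xi>\eta_0$ such that, for all $\eta\in[\eta_0,\xi)$, every height occurring in $q_\eta$ is below $\xi$.

Consider the promises $(j,\alpha_N,\nu,k)$ of $q$ with $j\in F$. Their coordinates lie in a single block of $q$ of height $\alpha_N$, so their channels are distinct by (P1). The values of the names $\dot C_j,\dot r_j$ are in $V[g][G_\beta][K]$. By Lemma \ref{lem:stat}, some $\xi\in E\cap\alpha_N$ belongs to the values of all the corresponding names $\dot\Sigma_j(k,\alpha_N)$. By Fact \ref{fac:clopen}, there is $\eta\in[\eta_0,\xi)$ such that $(\eta,\xi]$ is contained in all these sets.

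Let $q'=q_\eta$. Then $q'\in N_1\cap V=N$. So all coordinates of $q'$ are in $N$, and all its heights are below $\xi$. Choose $w\in K$ extending $q\rs\beta$ and $q'\rs\beta$ such that
\begin{equation}\label{eq:level}
w\Vdash(\eta,\xi]\subseteq\dot\Sigma_j(k,\alpha_N)\quad\text{whenever }(j,\alpha_N,\nu,k)\in\cP_q,\ j\in F.
\end{equation}

\begin{claim}
$w\cup q\cup q'$ is a condition.
\end{claim}
\begin{proof}
We verify the two assumptions of Lemma \ref{lem:union}. All coordinates below have stage at least $\beta$, so $w$ contributes nothing at them.

For the first assumption, it is enough to show that the promises relevant to a block of one of $q,q'$ all belong to that same condition.
\begin{itemize}
\item Let $(\alpha,s)$ be a block of $q'$, and consider a promise of $q$ of height $\alpha$ at some $j\in s$. This promise is low, and $j\in F$ by (\ref{eq:F}). By \ref{copy:a} it is a promise of $q'$.
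\item Let $(\alpha,s)$ be a block of $q$, and consider a promise of $q'$ of height $\alpha$ at some $j\in s$. The block is low and $j\in s\cap N\subseteq s^*$, so $j\in F$ by \ref{copy:b}. Since $\alpha<\eta_0\le\eta$, by \ref{copy:a} it is a promise of $q$.
\end{itemize}

For the second assumption, take a promise $(j,\alpha,\nu,k)$ of one of $q,q'$ and a point $\zeta\in(\nu,\alpha)$ at $j$ of the other. There is nothing to prove if $\zeta$ turns out to be a point at $j$ of the condition which makes the promise.
\begin{itemize}
\item Suppose the promise is in $q'$ and $\zeta\in\pt_q(j)$. Then $j\in N$ and $\zeta$ is low. If $\zeta$ comes from a promise of $q$, then $j\in F$ by (\ref{eq:F}). If it comes from a block of $q$, then $j\in s^*$, and $j\in F$ by \ref{copy:b}. In both cases $\zeta\in\pt_{q'}(j)$ by \ref{copy:a}.
\item Suppose the promise is in $q$ and $\zeta\in\pt_{q'}(j)$. Then $j\in N$, so $j\in F$ and $j$ has stage $\beta$. If $\zeta\le\eta$, then $\zeta\in\pt_q(j)$ by \ref{copy:a}. Otherwise $\eta<\zeta<\xi$. Since $\alpha>\zeta>\eta_0$, the promise is not low. If $\alpha=\alpha_N$, then $w$ forces $(\eta,\zeta]\subseteq\dot\Sigma_j(k,\alpha)$ by (\ref{eq:level}). If $\alpha>\alpha_N$, then $\nu<\alpha_N<\alpha$, and $q\rs\beta$ forces the same inclusion by (\ref{eq:high}).\qedhere
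\end{itemize}
\end{proof}
So $q'\in\cD\cap N$ is compatible with $q$, as required.
\end{proof}

\begin{proposition}\label{prop:omega1}
$\bQ_\delta$ preserves $\omega_1$.
\end{proposition}
\begin{proof}
Let $N$ be a model containing a condition $(p,\sigma,q)$ and a name $\dot f$ for a function from $\omega$ to $\omega_1$. By Lemma \ref{lem:good}, extend $(p,\sigma)$ to force that $N$ is good. All the heights in $q$ are below $\alpha_N$. So adding the block $(\alpha_N,N\cap I)$ to $q$ creates no new instance of (P1) or (P2), and $q\cup m^N_\delta$ is forced to be a condition. By Theorem \ref{thm:proper}, the resulting extension of $(p,\sigma,q)$ forces that the range of $\dot f$ is contained in $\alpha_N$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The generic clubs}

Let $K$ be $V[g][G]$-generic for $\bP_\delta$. For $j\in I$ put $D_j=\bigcup_{q\in K}\pt_q(j)$.

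\begin{lemma}\label{lem:clubs}
$D_j$ is a club. For every limit point $\alpha<\omega_1$ of $D_j$, some condition in $K$ has a promise with coordinate $j$ and height $\alpha$.
\end{lemma}
\begin{proof}
Let $\beta$ be the stage of $j$. To any condition we can add a promise $(j,\nu+1,\nu,0)$ with $\nu$ above all its heights. So $D_j$ is unbounded.

Now fix a limit ordinal $\alpha<\omega_1$ and a condition $q$. We extend $q$ so that it either has a promise at $j$ of height $\alpha$, or forces that $\alpha$ is not a limit point of $D_j$. By genericity this proves the second assertion, and hence also that $D_j$ is closed.

Consider the finitely many promises $(j,\alpha^*,\nu,k)$ of $q$ with $\nu<\alpha<\alpha^*$. By Fact \ref{fac:clopen} there are $w\le q\rs\beta$ in $\bP_\beta$ and $\eta<\alpha$, above all these $\nu$, with the following property. For each of these promises, $w$ forces that $(\eta,\alpha]$ is contained in $\dot\Sigma_j(k,\alpha^*)$, or forces that it is disjoint from $\dot\Sigma_j(k,\alpha^*)$. Replace $q$ by $w\cup q$.

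If the second alternative occurs for some promise, then by (P2) no extension of $q$ has a point at $j$ in $(\eta,\alpha]$. Otherwise add to $q$ a promise $(j,\alpha,\nu^*,k^*)$, where $\nu^*<\alpha$ is above $\pt_q(j)\cap\alpha$ and $k^*$ is a channel not used in $q$. (P1) is preserved because $k^*$ is new. (P2) is vacuous for the new promise, and it holds for the point $\alpha$ by the choice of $w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:osc}}

The forcing $\bQ_\delta$ is $\delta$-cc and preserves $\omega_1$, by Lemma \ref{lem:cc} and Proposition \ref{prop:omega1}. Each $\mu_\beta$ acquires a filtration, and these ordinals are cofinal in $\delta$. So $\delta$ becomes $\omega_2$. The complete suborder $\bP_{\min T}$ adds $\kappa$ Cohen reals. Since $|\bQ_\delta|=\kappa=\kappa^{<\delta}$, counting nice names gives $2^{\aleph_0}=2^{\aleph_1}=\kappa$.

It remains to verify $\OSC$ in $V[g][G][K]$. Let $C$ be a ladder system and $r\in2^\omega$, and let $A\subseteq\omega_1$ code $(C,r)$. By the $\delta$-cc, a nice $\bQ_\delta$-name for $A$ has size less than $\delta$. So there is $\iota<\kappa$ such that
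\[
A=\{\xi:(\xi,p,\sigma,q)\in z_\iota\text{ for some }p\in g,\ \sigma\in G,\ q\in K\}.
\]
Choose $\beta\in T$ so large that every $\sigma$ occurring in $z_\iota$ is in $V_\beta$, and every $q$ occurring in $z_\iota$ has all its coordinates in $I_{<\beta}$. Let $j=(\beta,\iota)$. Then $K\cap\bP_\beta$ evaluates $\dot A_j$ as $A$, and so it evaluates $(\dot C_j,\dot r_j)$ as $(C,r)$.

We claim that $(\lambda_\beta,\mu_\beta,\vec X^\beta,D_j)$ is a $C$-code for $r$. Let $\alpha$ be a limit point of $D_j$. By Lemma \ref{lem:clubs}, some condition in $K$ has a promise $(j,\alpha,\nu,k)$. By (P2),
\[
D_j\cap(\nu,\alpha)\subseteq\Sigma^\beta(C,r,k,\alpha).
\]
In particular the set on the right is non-empty, so $X^\beta_\xi\lhd_{\lambda_\beta}X^\beta_\alpha$ for all $\xi<\alpha$. For $\xi\in D_j\cap(\nu,\alpha)$ we therefore have
\[
t\bigl(\osc^C_{\lambda_\beta}(X^\beta_\xi,X^\beta_\alpha),k\bigr)=r\rs h^C_{\lambda_\beta}(X^\beta_\xi,X^\beta_\alpha).
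\]
Since $X^\beta_\alpha=\bigcup_{\xi<\alpha}X^\beta_\xi$, the numbers $h^C_{\lambda_\beta}(X^\beta_\xi,X^\beta_\alpha)$ tend to infinity as $\xi$ tends to $\alpha$. This is (\ref{eq:code}). \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $\psi_1$ be $\CB\wedge\neg\CH$, and let $\psi_2$ be $\OSC$. The sentence $\neg\CH$ says that every $\omega_1$-sequence of reals omits a real, so $\psi_1$ is equivalent to a $\Pi_2$-sentence. Item (\ref{main:1}) follows from Proposition \ref{prop:conj}.

For item (\ref{main:2}) and $\psi_1$, force $\CB+\CH$ by Theorem \ref{thm:LS}. Then add $\aleph_n$, or $\aleph_{\alpha+3}$, Cohen reals. By Fact \ref{fac:ccc}, $\CB$ still holds.

For $\psi_2$, apply Theorem \ref{thm:osc}. To get $2^{\aleph_0}=\aleph_n$, take $\kappa=\delta^{+(n-2)}$, which satisfies $\kappa^{<\delta}=\kappa$ by Hausdorff's formula. To get $2^{\aleph_0}>\aleph_\alpha$, take $\kappa=2^\nu$ for a large enough $\nu\ge\delta$. \qed

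\subsection{Proof of Corollary \ref{cor:main}}

\begin{description}
\item[\ref{cor:C} implies \ref{cor:A}] This is the known direction. Use the supercompact cardinal to force $\MM^{++}$. The extension satisfies $2^{\aleph_0}=\aleph_2$, and it satisfies $(*)$ by \cite{ASPSCH}. By Woodin's $\Pi_2$-maximality theorem \cite{WOODIN}, it satisfies every $\Pi_2$-sentence forcible over $V$; compare \cite[Thm.~5]{VIALE}.
\item[\ref{cor:A} implies \ref{cor:B}] Cut the extension at an inaccessible cardinal above the size of the forcing.
\item[\ref{cor:B} implies \ref{cor:C}] A supercompact cardinal is an inaccessible limit of measurables. If $\Phi$ is $\CH$, the two sentences of \cite{ALM} belong to $\KH(\Phi)$ and refute $\Phi$. If $\Phi$ is $2^{\aleph_0}=\aleph_n$ with $n\ge3$, or $2^{\aleph_0}>\aleph_2$, the two sentences of Theorem \ref{thm:main} do the same. \qed
\end{description}

\section{Some questions and comments}\label{sec:questions}

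\subsection*{What does a model of $\OSC$ with large continuum look like?}

Its club filter has no base of size less than $2^{\aleph_0}$, by the proof of Proposition \ref{prop:conj}. It also fails Chang's conjecture. To see this, fix a ladder system $C$. Since $2^{\aleph_0}>\aleph_2$, some pair $(\lambda,\mu)$ occurs in $C$-codes for $\aleph_3$ distinct reals. For each of these reals choose a function from $\omega_1$ to $\omega$ which picks a channel at every limit point of its club. Two distinct reals cannot use the same channel at a limit point of a club on which both codes apply. So we get $\aleph_3$ functions from $\omega_1$ to $\omega$, any two of which differ on a club. Chang's conjecture rules out even $\aleph_2$ such functions.

\subsection*{Are the large cardinals needed?}

For our pair of sentences they are. Deiser and Donder \cite{DEIDON} showed that $\CB$ has exactly the consistency strength of an inaccessible limit of measurables. We do not know whether some other pair satisfies Theorem \ref{thm:main} under a weaker hypothesis, or in $\ZFC$ alone.

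\subsection*{Can both sentences follow from the bounded proper forcing axiom?}

The model of $\CB$ that we use is obtained by semiproper forcing. We do not know whether Theorem \ref{thm:main} can be witnessed by two consequences of $\mathsf{BPFA}$. Such a pair would show that there is no strongest $\Pi_2$-fragment of $\mathsf{BPFA}$ compatible with $2^{\aleph_0}>\aleph_2$.

\begin{thebibliography}{99}

\bibitem{ASPGOL} D.~Asper\'o and M.~Golshani, \emph{The proper forcing axiom for $\aleph_1$-sized posets, $\omega_1$-linked symmetrically proper forcing, and the size of the continuum}, arXiv:2209.01395.

\bibitem{ALM} D.~Asper\'o, P.~Larson and J.~T.~Moore, \emph{Forcing axioms and the continuum hypothesis}, Acta Math. 210 (2013), 1--29.

\bibitem{ASPMOT} D.~Asper\'o and M.~A.~Mota, \emph{Forcing consequences of PFA together with the continuum large}, Trans. Amer. Math. Soc. 367 (2015), 6103--6129.

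\bibitem{ASPSCH} D.~Asper\'o and R.~Schindler, \emph{Martin's Maximum$^{++}$ implies Woodin's axiom $(*)$}, Ann. of Math. 193 (2021), 793--835.

\bibitem{CAIVEL} A.~E.~Caicedo and B.~Veli\v{c}kovi\'c, \emph{The bounded proper forcing axiom and well orderings of the reals}, Math. Res. Lett. 13 (2006), 393--408.

\bibitem{CUMSHE} J.~Cummings and S.~Shelah, \emph{Cardinal invariants above the continuum}, Ann. Pure Appl. Logic 75 (1995), 251--268.

\bibitem{DEIDON} O.~Deiser and D.~Donder, \emph{Canonical functions, non-regular ultrafilters and Ulam's problem on $\omega_1$}, J. Symbolic Logic 68 (2003), 713--739.

\bibitem{GILNEE} T.~Gilton and I.~Neeman, \emph{Abraham--Rubin--Shelah open coloring axiom with a large continuum}, J. Math. Log. 22 (2022).

\bibitem{KOS} P.~Koszmider, \emph{Semimorasses and nonreflection at singular cardinals}, Ann. Pure Appl. Logic 72 (1995), 1--23.

\bibitem{LARSHE} P.~Larson and S.~Shelah, \emph{Bounding by canonical functions, with CH}, J. Math. Log. 3 (2003), 193--215.

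\bibitem{MOOOCA} J.~T.~Moore, \emph{Open colorings, the continuum and the second uncountable cardinal}, Proc. Amer. Math. Soc. 130 (2002), 2753--2759.

\bibitem{MOOMRP} J.~T.~Moore, \emph{Set mapping reflection}, J. Math. Log. 5 (2005), 87--97.

\bibitem{NEE} I.~Neeman, \emph{Forcing with sequences of models of two types}, Notre Dame J. Form. Log. 55 (2014), 265--298.

\bibitem{SHEZAP} S.~Shelah and J.~Zapletal, \emph{Canonical models for $\aleph_1$-combinatorics}, Ann. Pure Appl. Logic 98 (1999), 217--259.

\bibitem{TOD} S.~Todor\v{c}evi\'c, \emph{Partition problems in topology}, Contemporary Mathematics 84, Amer. Math. Soc., 1989.

\bibitem{VIALE} M.~Viale, \emph{The model-companionship spectrum of set theory, generic absoluteness, and the Continuum problem}, arXiv:2101.07573.

\bibitem{WOODIN} W.~H.~Woodin, \emph{The axiom of determinacy, forcing axioms, and the nonstationary ideal}, second edition, de Gruyter, 2010.

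\end{thebibliography}

\end{document}
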